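\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{cite,url}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\vc}{VCdim}

\begin{document}

\title[Sample compression beyond ample sets]{Sample compression beyond ample sets:\\ a superlinear lower bound in the empirical VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every sample of an ample (lopsided) set of sign maps can be reconstructed from $d$ of its examples, where $d$ is the VC-dimension of the set restricted to the sample, its \emph{empirical VC-dimension}. Whether $O(d)$ examples suffice for arbitrary sets of sign maps is the empirical form of the sample compression conjecture of Floyd and Warmuth.

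We show that this form of the conjecture is false: $\Omega(d^{7/6}/\log^7 d)$ examples may be necessary. The bound holds for finite sets, for arbitrary reconstructors, and for any prescribed amount of side information. It follows that the same number of examples, now with $d$ the ordinary VC-dimension, is needed by every black-box reconstructor, i.e., one that inspects the concepts only at the retained points and at the point to be labeled. The general schemes of Moran and Yehudayoff and of Cai et al.\ are of this kind. The proof combines the Graham--Rothschild theorem with a construction of ordered systems of $\{\pm1,0\}$-sign maps from sparse vertices of polytopes. The original conjecture, in which the reconstructor may be tailored to the whole class, is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

Ample sets, introduced by Lawrence \cite{La} under the name of lopsided sets, were characterized combinatorially and geometrically by Bandelt, Chepoi, Dress, and Koolen \cite{BCDK1,BCDK2}. As recalled in \cite{BCDK2}, much of the present interest in them comes from learning theory, since they satisfy the sample compression conjecture in a very strong way. In this paper we ask whether this behavior extends, up to a constant factor, to all sets of sign maps, and we prove that it does not.

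\subsection*{Compression}
Let $E$ be a finite set and $L\subseteq\{\pm1\}^E$. The members of $L$ are also called \emph{concepts}. For $A\subseteq E$ let $L|_A$ be the set of their restrictions to $A$. The \emph{VC-dimension} $\vc(L)$ is the largest size of a set $A$ with $L|_A=\{\pm1\}^A$. A \emph{sample} of $L$ is a map $s\in L|_A$ for some $A=\dom(s)$, and the pairs $(e,s(e))$ are its \emph{examples}. The \emph{empirical VC-dimension} of $s$ (cf.\ \cite{SBWA}) is
$$d(s):=\vc(L|_{\dom(s)})\le \vc(L).$$

A \emph{$(k,b)$-reconstructor} on $E$ is any map $\rho$ that assigns a sign map $\rho(u,\omega)\in\{\pm1\}^E$ to each partial sign map $u$ defined on at most $k$ points and each \emph{message} $\omega\in\{0,1\}^b$. It \emph{recovers} a sample $s$ if $\rho(u,\omega)$ extends $s$ for some restriction $u$ of $s$ and some $\omega$. A \emph{sample compression scheme} for $L$ \cite{LW} is a reconstructor that recovers all samples of $L$. The \emph{sample compression conjecture} \cite{FW} asserts that there is always a scheme with $k+b=O(\vc(L))$.

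For ample sets, Moran and Warmuth \cite{MW} retain from $s$ the coordinates of a maximal cube of $L|_{\dom(s)}$ that contains $s$. These coordinates are shattered, so their theorem gives more than the conjecture asks for:

\medskip\noindent
{\it {\rm(1)} Compression of ample sets:} if $L$ is ample, then a single reconstructor recovers each sample $s$ from at most $d(s)$ examples and no message.

\medskip
For general $L$, the first bound polynomial in the dimension is due to Cai et al.\ \cite{Cai}. Their argument invokes the VC-dimension to count restrictions to subsets of the sample and to bound the size of nets inside the sample. For finite $L$ it thus also has an empirical reading (which we only mention for comparison):

\medskip\noindent
{\it {\rm(2)} Compression of arbitrary sets:} the samples with $d(s)\le d$ can be recovered from $O(d^2\log^2d)$ examples and $O(d\log^2d)$ bits.

\subsection*{Our results}
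We prove that the linear bound of (1) cannot be attained in (2). Let $D_n$ be the set of the $n$ coordinate functions $e\mapsto e(i)$ on the ground set $E=\{\pm1\}^n$. Our main result is Theorem~\ref{main}:

\medskip\noindent
{\it {\rm(3)} Superlinearity:} for all large $d$ and all $b$ there is an $n$ such that every $(k,b)$-reconstructor recovering the samples $s$ of $D_n$ with $d(s)\le d$ has
$$k=\Omega\big(d^{7/6}/\log^7d\big).$$

\medskip
Nothing is assumed about the reconstructor: it knows the class, it may output any sign map, and the length of the message may be any function of $d$.

Statement (3) has a consequence for the ordinary VC-dimension. Present a class as a list $s_1,\dots,s_n$ of sign maps, repetitions allowed, and call $(s_1(e),\dots,s_n(e))$ the \emph{column} of a point $e$. A reconstruction rule for such lists is \emph{black-box} if the label it gives to $e$ is a function of the column of $e$, the columns and labels of the retained points, and the message. Any rule that finds the first concepts consistent with various labelings of retained points, and then lets them vote, is black-box. This covers the reconstructors of \cite{MY} and \cite{Cai}. Corollary~\ref{blackbox} states:

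\medskip\noindent
{\it {\rm(4)} No linear black-box scheme:} a black-box rule that works for all finite classes of VC-dimension at most $d$, with messages of length bounded in terms of $d$, must retain $\Omega(d^{7/6}/\log^7d)$ examples.

\medskip
Both statements come from a construction in $\{\pm1,0\}^W$. The barycenters of the faces of a cubihedron form an upward closed set \cite{BCDK2}: each zero can be replaced by either sign. Such a set contains the zero map only if it is all of $\{\pm1,0\}^W$. We consider a weak, ordered version of upward closure, called $k$-elusiveness (Definition~\ref{def-elusive}). Given any $k$ coordinates, it asks for one further coordinate at which each zero can be replaced by either sign, without changing the given $k$ coordinates and by moving to an earlier sign map. This no longer forces dimension of order $k$ (Theorem~\ref{elusive}):

\medskip\noindent
{\it {\rm(5)} Small elusive sequences:} there are $k$-elusive sequences having only $2^{O(k^{6/7}\log^6k)}$ distinct restrictions to any $k$ coordinates.

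\medskip
We stress that these results do not refute the original conjecture. The VC-dimension of $D_n$ is $\lfloor\log_2n\rfloor$, and our $n$ is a Ramsey number. What they show is that a proof of the conjecture must use the dimension of the class outside the sample, and that its reconstructor cannot be black-box.

\subsection*{Historical note}
Linear schemes are known for maximum sets \cite{FW,CCMW}, ample sets \cite{MW}, and complexes of oriented matroids \cite{CKP}. Embedding a class in an ample set may raise its dimension exponentially \cite{CCHMY}. The general bound $2^{O(d)}$ of Moran and Yehudayoff \cite{MY} was improved in 2026 to the near-quadratic bound of \cite{Cai}; see \cite{ZRL} for an account of subsequent $O(d^2)$ bounds and for bounds depending on $\#E$.

The superlinear lower bounds in the literature restrict the scheme or leave the binary total setting. Stable schemes may need $\Omega(d^2)$ examples \cite{HS,BCIM}, though the classes of \cite{HS} have ordinary schemes of linear size. Proper schemes may need exponential size \cite{Proper}. Partial and multiclass concept classes may have no bounded scheme at all \cite{AHHM,Pab}. In (3), by contrast, the concepts are total and binary, all of them count towards $d(s)$, and the reconstructor is unrestricted.

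Several ideas below have earlier sources. The first representatives of the cells of an ordered class are the central object of \cite{Cai}, and elusive sequences are designed to defeat them. Ramsey's theorem was used to make a learning rule homogeneous in \cite{ALMM}. Digraphs of large girth in which all small sets are dominated were constructed in \cite{AHLNVW}; we give a direct construction because we need a bound on their size. The sampling step in Lemma~\ref{thresholds} is Maurey's empirical method \cite{Pi}.

\subsection*{Organization}
Section~\ref{prelim} collects notation and standard tools. In Section~\ref{sec-elusive} we turn elusive sequences into lower bounds. Sections~\ref{sec-profiles} and~\ref{sec-states} contain the construction, and the main results are deduced in Section~\ref{sec-main}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We write $\#X$ for the size of $X$, $[n]$ for $\{1,\dots,n\}$, and $\supp(c)$ for the set on which a real map $c$ is nonzero. For real maps $w,c$ on the same finite set, $\langle w,c\rangle=\sum_zw(z)c(z)$ and $\|c\|_1=\sum_z|c(z)|$.

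\subsection{Rigid surjections}
A surjection $f:[n]\to[m]$ is \emph{rigid} if $\min f^{-1}(1)<\dots<\min f^{-1}(m)$. Compositions of rigid surjections are rigid. The Graham--Rothschild theorem \cite{GR} says that for all $\mu\le m$ and $C$ there is an $n$ with the following property: for every $C$-coloring of the rigid surjections $[n]\to[\mu]$ there is a rigid surjection $f:[n]\to[m]$ such that all maps $g\circ f$, with $g:[m]\to[\mu]$ a rigid surjection, have the same color. Applying it once for each $\mu$ and composing the resulting surjections, we get:

\begin{lemma}\label{ramsey}
For all $m$ and $C$ there is an $n$ such that, for every $C$-coloring of the rigid surjections $[n]\to[\mu]$, $1\le\mu\le m$, there is a rigid surjection $f:[n]\to[m]$ for which the color of $g\circ f$, where $g:[m]\to[\mu]$ is a rigid surjection, depends only on $\mu$.
\end{lemma}

\subsection{Four standard facts}
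\begin{itemize}
\item[(F1)] (Hoeffding's inequality.) The average of $s$ independent random variables with values in $[0,10]$ deviates from its mean by more than $\delta$ with probability at most $2\exp(-s\delta^2/50)$.
\item[(F2)] Consider at most $n$ independent events, each of probability at most $\pi$. If $j\ge6n\pi$, then at least $j$ of them occur with probability at most $2^{-j}$.
\item[(F3)] If $f_1,\dots,f_n$ are affine functions on $\mathbb R^D$, then there are at most $(n+1)^D$ sets of the form $\{i:f_i(x)\ge0\}$ with $x\in\mathbb R^D$. (These sets have VC-dimension at most $D$, and the Sauer--Shelah--Perles inequality applies.)
\item[(F4)] At a vertex of a polytope $\{x\ge0:Ax\le a\}$, the number of positive coordinates is at most the number of tight inequalities in $Ax\le a$.
\end{itemize}

\section{Elusive sequences}\label{sec-elusive}

In this section we reduce the lower bound to a finite problem in which no reconstructor appears.

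\begin{definition}[Elusiveness]\label{def-elusive}
Let $W$ be a finite set. A sequence $t_1,\dots,t_m$ in $\{\pm1,0\}^W$, repetitions allowed, is \emph{$k$-elusive} if $t_m$ is the zero map and for every $T\subseteq W$ with $\#T\le k$ there is an $a\in W$ such that
\begin{equation}\label{eq-elusive}
\text{if }t_i(a)=0\text{ and }\sigma\in\{\pm1\},\text{ then }t_j|_T=t_i|_T\text{ and }t_j(a)=\sigma\text{ for some }j<i.
\end{equation}
\end{definition}

\begin{example}
For $\#W=k+1$, list $\{\pm1,0\}^W$ by increasing number of zeros, i.e., list the faces of the cube by increasing dimension. This sequence is $k$-elusive: take $a\notin T$. It has $3^k$ restrictions to any $k$ coordinates.
\end{example}

\begin{proposition}\label{reduction}
Let $d<k$ be positive integers. Suppose that some $k$-elusive sequence has at most $2^d$ distinct restrictions to each set of at most $k$ coordinates. Then for every $b$ there is an $n$ such that every $(k,b)$-reconstructor on $\{\pm1\}^n$ fails to recover some sample $s$ of $D_n$ with $d(s)\le d$.
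\end{proposition}

\begin{proof}
Let $t_1,\dots,t_m\in\{\pm1,0\}^W$ be the sequence. For $x=(a,\sigma)\in W\times\{\pm1\}$ define $v_x\in\{\pm1\}^m$ by
$$v_x(i):=\begin{cases}t_i(a)&\text{if }t_i(a)\ne0,\\ \sigma&\text{if }t_i(a)=0.\end{cases}$$
In particular $v_x(m)=\sigma$. For a rigid surjection $f:[n]\to[m]$, let $s_f$ be the map that assigns the label $v_x(m)$ to each point $v_x\circ f\in\{\pm1\}^n$. It is a restriction of the $i$th coordinate function for any $i\in f^{-1}(m)$, hence a sample of $D_n$. The value of the $i$th coordinate function at $v_{(a,\sigma)}\circ f$ depends on $i$ only through $t_{f(i)}(a)$. Thus $D_n$ has at most $2^d$ restrictions to any $d+1\le k$ points of $\dom(s_f)$, whence $d(s_f)\le d$.

Let $\rho$ be a $(k,b)$-reconstructor on $\{\pm1\}^n$. Given a rigid surjection $\varphi:[n]\to[\mu]$ and a partial sign map $u$ defined on at most $k$ points of $\{\pm1\}^\mu$, let $u^\varphi$ be the partial sign map $v\circ\varphi\mapsto u(v)$ on $\{\pm1\}^n$. Color $\varphi$ by the table
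$$(u,\omega,v)\longmapsto\rho(u^\varphi,\omega)(v\circ\varphi),$$
where $\omega\in\{0,1\}^b$ and $v\in\{\pm1\}^\mu$. For $\mu\le m$, the number of possible tables is bounded in terms of $m,k,b$. We may therefore choose $n$, independently of $\rho$, and then $f$ as in Lemma~\ref{ramsey}.

Suppose that $\rho$ recovers $s_f$ from a message $\omega$ and the restriction $u_0$ of $s_f$ to the points $v_z\circ f$, $z\in X$, where $\#X\le k$. Let $T\subseteq W$ be the projection of $X$, take $a$ as in \eqref{eq-elusive}, and put $x=(a,+1)$ and $y=(a,-1)$. Compare the two sequences of patterns
$$\pi_i^x:=\big((v_z(i))_{z\in X},\,v_x(i)\big),\qquad \pi_i^y:=\big((v_z(i))_{z\in X},\,v_y(i)\big)\qquad(i\in[m]).$$
If $t_i(a)\ne0$, then $\pi_i^x=\pi_i^y$. If $t_i(a)=0$, then by \eqref{eq-elusive} both $\pi_i^x$ and $\pi_i^y$ have already occurred in both sequences. Hence the two sequences contain the same distinct patterns $\pi_1,\dots,\pi_\mu$, in the same order of first appearance. Define rigid surjections $g_x,g_y:[m]\to[\mu]$ by $\pi_i^x=\pi_{g_x(i)}$ and $\pi_i^y=\pi_{g_y(i)}$. Reading $\pi_1,\dots,\pi_\mu$ coordinatewise, we obtain maps $\bar v_z$ $(z\in X)$ and $\bar v$ in $\{\pm1\}^\mu$ with
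$$v_z=\bar v_z\circ g_x=\bar v_z\circ g_y,\qquad v_x=\bar v\circ g_x,\qquad v_y=\bar v\circ g_y.$$
Let $u$ assign the label $v_z(m)$ to $\bar v_z$ for $z\in X$. Then $u^{g_x\circ f}=u^{g_y\circ f}=u_0$. Since $g_x\circ f$ and $g_y\circ f$ have the same color, their tables agree at $(u,\omega,\bar v)$, that is,
$$\rho(u_0,\omega)(v_x\circ f)=\rho(u_0,\omega)(v_y\circ f).$$
But $s_f$ gives these two points opposite labels, a contradiction.
\end{proof}

\section{Profiles and thresholds}\label{sec-profiles}

From now on $r$ is a sufficiently large integer, and
\begin{gather*}
k=r^7,\qquad\lambda=\lceil\ln k\rceil,\qquad M=r^5,\qquad J=\lambda^4r^5,\qquad N=\lambda r^6,\\
p=2\lambda r,\qquad\ell=6\lambda r,\qquad\eta=2^{-p-1},\qquad\varepsilon=r^{-2}.
\end{gather*}
Our sign maps will record how certain linear forms compare with certain thresholds. In this section we prepare both. Any $k$ of the forms will be dominated by a further one. As long as this further form is bounded, few of the $k$ forms can be close to their thresholds.

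\begin{lemma}\label{digraph}
There is a digraph with no closed walk of length $1,\dots,2\ell$ in which every set of at most $k^{p+1}$ vertices has a common in-neighbor, and whose vertex set $V$ satisfies $\log\log\#V=O(\lambda^3r^2)$.
\end{lemma}

\begin{proof}
Put $A=k^{p+1}$. The vertices are the tuples $(S_0,\dots,S_{2\ell})$ of subsets of $[A^{2\ell+1}]$ such that $\#S_0=1$ and, for $i\ge1$, $\#S_i\le A^i$ and $S_0\cap S_i=\varnothing$. There is an arc $x\to z$ if $S_i(z)\subseteq S_{i+1}(x)$ for all $i<2\ell$. A closed walk of length $i\le2\ell$ through $x$ would give $S_0(x)\subseteq S_i(x)$, which is excluded. Given at most $A$ vertices, let $S_{i+1}$ be the union of their $i$th sets. Then $S_1\cup\dots\cup S_{2\ell}$ has fewer than $A^{2\ell+1}$ elements, and any singleton $S_0$ outside it completes a common in-neighbor. Finally, $\log_2\#V\le(2\ell+1)A^{2\ell+1}$.
\end{proof}

\begin{definition}[Profiles]
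A \emph{profile} is a tuple $\beta=(x_\beta;P_1(\beta),\dots,P_p(\beta))$, where $x_\beta\in V$ and each $P_i(\beta)$ is a set of at most $k^i$ out-neighbors of $x_\beta$. Its \emph{weight map} $w_\beta:V\to[\eta,\frac12]$ is given by $w_\beta(z)=2^{-i}$ if $i$ is the least index with $z\in P_i(\beta)$, and by $w_\beta(z)=\eta$ if there is no such index. We denote the set of all profiles by $B$. A \emph{team} is a nonempty set of at most $k$ profiles.
\end{definition}

The sets $P_i(\beta)$ have fewer than $k^{p+1}$ elements in total, and $\#B\le(\#V+1)^{k^{p+1}}$.

\begin{lemma}\label{successor}
For every team $T$ there is a profile $\alpha=\alpha(T)\notin T$ such that for all $\beta\in T$:
\begin{itemize}
\item[\rm(i)] $w_\alpha(x_\beta)=\frac12$;
\item[\rm(ii)] $w_\alpha(z)\ge\frac12w_\beta(z)$ for all $z\in V$;
\item[\rm(iii)] $w_\beta(x_\alpha)=w_\alpha(x_\alpha)=\eta$.
\end{itemize}
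\end{lemma}

\begin{proof}
Put $P_1(\alpha)=\{x_\beta:\beta\in T\}$ and $P_{i+1}(\alpha)=\bigcup_{\beta\in T}P_i(\beta)$ for $1\le i<p$, and let $x_\alpha$ be a common in-neighbor of all these vertices. Then (i) is clear. So is (ii) when $w_\beta(z)>2^{-p}$, and otherwise $w_\alpha(z)\ge\eta\ge\frac12w_\beta(z)$. Since $x_\alpha\to x_\beta$ and there are no closed walks of length 1 or 2, the vertex $x_\alpha$ differs from $x_\beta$ and is an out-neighbor neither of $x_\beta$ nor of itself. This gives $\alpha\notin T$ and (iii).
\end{proof}

The large girth is needed for the next lemma.

\begin{lemma}\label{direction}
For every $Z\subseteq B$ with $\#Z\le N$ there is a map $y:Z\to\mathbb R_{\ge0}$ with $\|y\|_1\le4e^{\lambda r}$ and
$$1+\sum_{\gamma\in Z}y(\gamma)w_\beta(x_\gamma)\le My(\beta)\qquad\text{for all }\beta\in Z.$$
\end{lemma}

\begin{proof}
Turn $Z$ into a digraph by letting $\beta\to\gamma$ whenever $x_\beta\to x_\gamma$. It has no closed walk of length $1,\dots,2\ell$. Let $n_j$ be the number of its walks with $j$ vertices, and let $n_0=1$. For $j\le\ell$, such a walk has distinct vertices. It is also determined by its vertex set, since two walks visiting a pair of vertices in opposite orders would yield a closed walk of length less than $2\ell$. As $N/M=\lambda r$, we get $n_j/M^j\le(\lambda r)^j/j!$ for $j\le\ell$, and in particular $n_\ell/M^\ell\le(e/6)^\ell\le\frac12$. Together with $n_{i+j}\le n_in_j$, this gives $\sum_{j\ge0}n_j/M^j\le2e^{\lambda r}$.

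Let $n_j(\beta)$ count the walks with $j$ vertices that start at $\beta$, and put $y(\beta):=2\sum_{j\ge1}n_j(\beta)/M^j$. Then $\|y\|_1\le4e^{\lambda r}$ and $My(\beta)=2+\sum_{\beta\to\gamma}y(\gamma)$. It remains to observe that $w_\beta(x_\gamma)=\eta$ unless $\beta\to\gamma$, and that $\eta\|y\|_1\le2(e/4)^{\lambda r}\le1$.
\end{proof}

\begin{definition}[Good thresholds]
A map $\tau:B\to[1,2]$ is \emph{good} for a team $T$ if, for all $\theta\in[0,5]$ and all $c:V\to\mathbb R_{\ge0}$ with
\begin{equation}\label{eq-size}
\sum_{z\in V}c(z)\max_{\beta\in T}w_\beta(z)\le10,
\end{equation}
the quantity $|\theta+\langle w_\beta,c\rangle-\tau(\beta)|$ is at most $\varepsilon$ for at most $J/2$ profiles $\beta\in T$, and is at most $1/r$ for at most $N/2$ profiles $\beta\in T$.
\end{definition}

\begin{lemma}\label{thresholds}
Let $j_0=\lceil k\log_2\#B\rceil+1$ and $G=2kj_0$, so that $\log G=O(\lambda^3r^2)$. There are maps $\tau_1,\dots,\tau_G:B\to[1,2]$ such that, for every team, fewer than $j_0$ of them fail to be good.
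\end{lemma}

\begin{proof}
Fix a team $T$ and put $\bar w=\max_{\beta\in T}w_\beta$. We first approximate the vectors $(\theta+\langle w_\beta,c\rangle)_{\beta\in T}$ by the members of a small set. Given $c$ satisfying \eqref{eq-size}, let $Y\in[0,10]^T$ be the random vector that equals $(10w_\beta(z)/\bar w(z))_{\beta\in T}$ with probability $c(z)\bar w(z)/10$ for each $z\in V$, and equals $0$ with the remaining probability. Its mean is $(\langle w_\beta,c\rangle)_{\beta\in T}$. Put $s=100\lambda r^4$. By (F1), and since $2ke^{-2\lambda}<1$, some average of $s$ values of $Y$ is within $\varepsilon$ of this mean in every coordinate.

All vertices $z$ outside the sets $P_i(\beta)$, $\beta\in T$, give the same value of $Y$. So the values of $Y$ lie in a set of at most $k^{p+3}$ vectors that does not depend on $c$. Rounding $\theta$ to a multiple of $\varepsilon$, we obtain a set $\mathcal N\subseteq\mathbb R^T$ with
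$$\#\mathcal N\le k^{(p+3)s+1}\le\exp(300\lambda^3r^5)$$
which approximates each of our vectors within $2\varepsilon$ in every coordinate.

Now choose the values of $\tau$ independently and uniformly from $[1,2]$. For $v\in\mathcal N$ and $\Delta\in\{\varepsilon,1/r\}$, each event $|v(\beta)-\tau(\beta)|\le3\Delta$ has probability at most $6\Delta$. If $\tau$ is not good for $T$, then for some $v$ at least $J/2$ of these events occur with $\Delta=\varepsilon$, or at least $N/2$ occur with $\Delta=1/r$. We have $J/2\ge36k\varepsilon$, $N/2\ge36k/r$, and $N\ge J$. By (F2), $\tau$ fails to be good for $T$ with probability at most
$$2\exp(300\lambda^3r^5)\,2^{-\lambda^4r^5/2}\le\frac1{12k}.$$
Take $G$ independent copies of $\tau$. By (F2) again, at least $j_0$ of them fail for $T$ with probability at most $2^{-j_0}$. There are at most $(\#B)^k<2^{j_0}$ teams, and the lemma follows.
\end{proof}

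\section{Sparse states and their sign maps}\label{sec-states}

Throughout this section we fix a map $\tau:B\to[1,2]$. We define a set $H_\tau\subseteq\{\pm1,0\}^B$, count its restrictions, and order it so that \eqref{eq-elusive} holds for the teams for which $\tau$ is good.

\begin{definition}[States]
A \emph{state} is a triple $\xi=(\theta,c,q)$ with $\theta\ge0$, $c:V\to\mathbb R_{\ge0}$, and $q:B\to\mathbb R_{\ge0}$. We call $\theta$ its \emph{level}. The \emph{load} of a profile $\beta$ is
\begin{equation}\label{eq-load}
u_\beta(\xi):=\theta+\langle w_\beta,c\rangle+\sum_{\gamma\in B}q(\gamma)w_\beta(x_\gamma).
\end{equation}
The state \emph{allows} at $\beta$ the sign
\begin{equation}\label{eq-allow}
\begin{aligned}
+1&\quad\text{if}\quad u_\beta(\xi)\ge\tau(\beta),\\
0&\quad\text{if}\quad u_\beta(\xi)\le\tau(\beta)+\varepsilon+Mq(\beta),\\
-1&\quad\text{if}\quad Mq(\beta)\ge1.
\end{aligned}
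\end{equation}
It is \emph{sparse} if $\theta\le5$, $\#\supp(c)\le J$, $\#\supp(q)\le N$, and $\|q\|_1\le11$.
\end{definition}

A state may allow several signs at the same profile. One can think of $q(\beta)$ as a payment that keeps the sign $0$ available at $\beta$ while the level rises. By Lemma~\ref{successor}(i), all payments made for a team $T$ show up in the load of $\alpha(T)$.

For a sparse state, let $\tilde u_\beta(\xi)$ be obtained from \eqref{eq-load} by omitting from the last sum the terms with $w_\beta(x_\gamma)<2^{-\lambda}$. Since $11\cdot2^{-\lambda}\le\varepsilon$,
\begin{equation}\label{eq-round}
u_\beta(\xi)-\varepsilon\le\tilde u_\beta(\xi)\le u_\beta(\xi).
\end{equation}
The \emph{default sign} at $\beta$ is $+1$ if $\tilde u_\beta(\xi)\ge\tau(\beta)$ and $0$ otherwise. By \eqref{eq-round}, the default sign is always allowed.

\begin{definition}[The set $H_\tau$]
A sparse state \emph{represents} $h\in\{\pm1,0\}^B$ if it allows $h(\beta)$ at every $\beta\in B$, and $h(\beta)$ differs from the default sign for at most $N$ profiles $\beta$. Let $H_\tau$ be the set of all maps represented by some sparse state.
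\end{definition}

The zero state represents the zero map, so $0\in H_\tau$.

\begin{lemma}\label{count}
For every team $T$, the set $H_\tau$ has at most $2^{O(\lambda^6r^6)}$ distinct restrictions to $T$, with an absolute implied constant.
\end{lemma}

\begin{proof}
The vector $(\tilde u_\beta(\xi))_{\beta\in T}$ is a linear combination of the all-ones vector, at most $J$ vectors $(w_\beta(z))_{\beta\in T}$ with $z\in V$, and at most $N$ truncated vectors, in which the entries below $2^{-\lambda}$ have been replaced by $0$. There are at most $k^{p+3}$ distinct vectors $(w_\beta(z))_{\beta\in T}$. A truncated vector vanishes unless $z\in P_i(\beta)$ for some $\beta\in T$ and $i\le\lambda$, so there are at most $k^{\lambda+3}$ of those. Once the vectors are chosen, (F3) bounds the number of default sign maps on $T$ as the coefficients vary. Finally, at most $N$ signs are altered. Hence the number of restrictions is at most
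$$k^{(p+3)J}\cdot k^{(\lambda+3)N}\cdot(k+1)^{J+N+1}\cdot(2k+1)^N.$$
The logarithm of this product is $O(\lambda pJ+\lambda^2N)=O(\lambda^6r^6)$.
\end{proof}

The next lemma is the heart of the construction. Put $\delta:=\frac14e^{-\lambda r}$.

\begin{lemma}\label{raise}
Let $\tau$ be good for the team $T$, and let $\alpha=\alpha(T)$. Suppose that $h$ is represented by a sparse state $\xi_0$ of level $\theta_0$ with $u_\alpha(\xi_0)\le4$. Then for each $\sigma\in\{\pm1\}$, some sparse state of level at least $\theta_0+\delta$ represents a map $h^\sigma$ with $h^\sigma|_T=h|_T$ and $h^\sigma(\alpha)=\sigma$.
\end{lemma}

\begin{proof}
For $x\ge4$, let $Q_x$ be the set of all states $\xi=(\theta,c,q)$, sparse or not, such that $\supp(q)\subseteq T$, $u_\alpha(\xi)\le x$, and $\xi$ allows $h(\beta)$ at every $\beta\in T$. Apart from nonnegativity, $Q_x$ is defined by $\#T+1$ linear inequalities, and it is bounded because all weights are positive. If in $\xi_0$ we transfer the mass $q(\gamma)$ to $c(x_\gamma)$ for every $\gamma\notin T$, then no load changes, and we get a point of $Q_4$ of level $\theta_0$. Let $F(x)$ be the maximal level in $Q_x$. The function $F$ is concave, and $F(4)\ge\theta_0$.

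Let $\xi=(\theta,c,q)$ be a vertex of $Q_5$ of level $\theta=F(5)$. Clearly $\theta\le5$. Put
$$Z:=\Big\{\beta\in T:\ Mq(\beta)>\frac1{2r}\ \text{ or }\ |u_\beta(\xi)-\tau(\beta)|\le\frac1r\Big\}.$$

\smallskip\noindent\emph{The set $Z$ is small.}
Define $c'(z):=c(z)+\sum_{\gamma:\,x_\gamma=z}q(\gamma)$, so that $u_\beta(\xi)=\theta+\langle w_\beta,c'\rangle$ for all $\beta$. Since $u_\alpha(\xi)\le5$, Lemma~\ref{successor}(ii) shows that $c'$ satisfies \eqref{eq-size}, and Lemma~\ref{successor}(i) shows that $\|q\|_1\le10$. As $\tau$ is good for $T$,
$$\#Z\le20rM+N/2\le N-2.$$
Consider $\beta\in T-Z$. Then $h(\beta)\ne-1$, and \eqref{eq-allow} together with $\varepsilon+\frac1{2r}\le\frac1r$ gives
\begin{equation}\label{eq-margin}
u_\beta(\xi)>\tau(\beta)+\tfrac1r\ \text{ if }h(\beta)=+1,\qquad u_\beta(\xi)<\tau(\beta)-\tfrac1r\ \text{ if }h(\beta)=0.
\end{equation}
In particular, the inequality of $Q_5$ that belongs to $\beta$ is not tight.

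\smallskip\noindent\emph{The vertex has small support.}
Let $Z_0\subseteq Z$ be the set of profiles whose inequalities are tight. By (F4),
$$\#\supp(c)+\#\supp(q)\le\#Z_0+1.$$
Hence $\#\supp(q)\le N-1$. Moreover, if $\beta\in Z_0$ and $q(\beta)=0$, then $u_\beta(\xi)-\tau(\beta)\in\{0,\varepsilon\}$. As $\tau$ is good for $T$, there are at most $J/2$ such profiles. Thus $\#Z_0\le\#\supp(q)+J/2$, whence $\#\supp(c)\le J/2+1\le J$.

\smallskip\noindent\emph{The level has risen.}
Take the map $y$ given by Lemma~\ref{direction} for $Z$, extend it by zero, and consider $\xi_t:=(\theta+t,c,q+ty)$ for $t>0$. No load and no value of $q$ decreases, so the inequalities for the signs $\pm1$ remain valid. The inequality for the sign $0$ remains valid at $\beta\in Z$ by Lemma~\ref{direction}, and at $\beta\in T-Z$ for small $t$ by \eqref{eq-margin}. The load of $\alpha$ increases by $tR$, where $R=1+\frac12\|y\|_1\le3e^{\lambda r}$.

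This has two consequences. First, $u_\alpha(\xi)=5$, for otherwise $\xi_t\in Q_5$ for small $t$, contrary to the maximality of $\theta$. Second, $F(5+tR)\ge F(5)+t$ for small $t$. By concavity the slope of $F$ on $[4,5]$ is then at least $1/R$, and so
$$\theta=F(5)\ge\theta_0+\tfrac13e^{-\lambda r}.$$

\smallskip\noindent\emph{The new sign maps.}
Obtain $\xi'$ from $\xi$ by raising $q(\alpha)$ from $0$ to $1/M$ and lowering the level by $\eta/M\le\frac1{12}e^{-\lambda r}$. Then $\xi'$ is a sparse state of level at least $\theta_0+\delta$. By Lemma~\ref{successor}(iii), the loads on $T\cup\{\alpha\}$ are unchanged. Hence $\xi'$ allows $h(\beta)$ at every $\beta\in T$, and it allows both $+1$ and $-1$ at $\alpha$. Let $h^\sigma$ agree with $h$ on $T$, equal $\sigma$ at $\alpha$, and take the default signs of $\xi'$ elsewhere. By \eqref{eq-round} and \eqref{eq-margin}, $h^\sigma$ also has the default sign on $T-Z$. So it differs from the default signs only within $Z\cup\{\alpha\}$, and $\xi'$ represents it.
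\end{proof}

\begin{proposition}\label{order}
There is a function $\Phi:H_\tau\to\mathbb R$ with the following property. If $\tau$ is good for a team $T$, $h\in H_\tau$ vanishes at $\alpha(T)$, and $\sigma\in\{\pm1\}$, then some $h^\sigma\in H_\tau$ satisfies
$$h^\sigma|_T=h|_T,\qquad h^\sigma(\alpha(T))=\sigma,\qquad\Phi(h^\sigma)>\Phi(h).$$
\end{proposition}

\begin{proof}
Let $\Theta(h)\in[0,5]$ be the supremum of the levels of the sparse states representing $h$, and let $\zeta(h)$ be the number of zeros of $h$. Put $\delta':=\delta/(2\#B)$ and $\Phi(h):=\Theta(h)-\delta'\zeta(h)$. Write $\alpha=\alpha(T)$, and represent $h$ by a sparse state $\xi_0=(\theta_0,c,q)$ with $\theta_0>\Theta(h)-\delta'$.

If $u_\alpha(\xi_0)\le4$, take $h^\sigma$ from Lemma~\ref{raise}. Then
$$\Phi(h^\sigma)\ge\theta_0+\delta-\delta'\#B\ge\theta_0+\delta'>\Theta(h)\ge\Phi(h).$$

If $u_\alpha(\xi_0)>4$, then the default sign at $\alpha$ is $+1$, so $h$ already differs from the default there. As $\xi_0$ allows $0$ at $\alpha$, we have $Mq(\alpha)\ge4-2-\varepsilon\ge1$. Thus $\xi_0$ allows all three signs at $\alpha$, and it represents the map $h^\sigma$ obtained from $h$ by changing the value at $\alpha$ to $\sigma$. Therefore $\Phi(h^\sigma)\ge\theta_0-\delta'(\zeta(h)-1)>\Phi(h)$.
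\end{proof}

\section{The lower bounds}\label{sec-main}

Lemma~\ref{thresholds} provides many threshold maps, most of which are good for any given team. To combine the sets $H_{\tau_g}$, we let each coordinate carry a short list of indices $g$ for which it never vanishes.

\begin{theorem}\label{elusive}
There is a constant $C$ such that, for every sufficiently large $r$ and $k=r^7$, some $k$-elusive sequence has at most $2^{Cr^6\ln^6r}$ distinct restrictions to each set of at most $k$ coordinates.
\end{theorem}

\begin{proof}
Take $j_0$, $G$, and $\tau_1,\dots,\tau_G$ from Lemma~\ref{thresholds}. Let $W$ be the set of all pairs $(\beta,\Gamma)$ with $\beta\in B$, $\Gamma\subseteq[G]$, and $\#\Gamma<j_0$. For $g\in[G]$ and $h\in H_{\tau_g}$ define $t_{g,h}\in\{\pm1,0\}^W$ by
$$t_{g,h}(\beta,\Gamma):=\begin{cases}+1&\text{if }g\in\Gamma,\\ h(\beta)&\text{if }g\notin\Gamma.\end{cases}$$
For $g=1,\dots,G$ in turn, list the maps $t_{g,h}$ in nonincreasing order of the function $\Phi$ of Proposition~\ref{order}. Append the zero map at the end. By Lemmas~\ref{thresholds} and~\ref{count}, the resulting sequence has at most $1+G\cdot2^{O(\lambda^6r^6)}=2^{O(r^6\ln^6r)}$ restrictions to any set of at most $k$ coordinates.

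To prove elusiveness, let $T'\subseteq W$ have at most $k$ elements; we may assume that it is nonempty. Let $T$ be the team of the profiles occurring in $T'$, let $\Gamma_T$ be the set of all $g$ such that $\tau_g$ is not good for $T$, and put $a:=(\alpha(T),\Gamma_T)\in W$.

Suppose that $t_{g,h}(a)=0$. Then $\tau_g$ is good for $T$ and $h(\alpha(T))=0$. For $h^\sigma$ as in Proposition~\ref{order}, the term $t_{g,h^\sigma}$ precedes $t_{g,h}$, agrees with it on $T'$, and equals $\sigma$ at $a$. This is \eqref{eq-elusive}.

It remains to treat the last term. Since $(k+1)j_0\le G$, some $g\in[G]$ belongs to none of the sets $\Gamma$ occurring in $T'\cup\{a\}$. The term $t_{g,0}$ vanishes on $T'\cup\{a\}$. Hence the two earlier terms just found for $t_{g,0}$ also serve for the zero map.
\end{proof}

\begin{theorem}\label{main}
There is a constant $c_0>0$ with the following property. For every sufficiently large $d$ and every $b$ there is an $n$ such that, whenever
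$$k'\le c_0\,\frac{d^{7/6}}{\ln^7d},$$
every $(k',b)$-reconstructor on $\{\pm1\}^n$ fails to recover some sample of $D_n$ of empirical VC-dimension at most $d$.
\end{theorem}

\begin{proof}
Let $r$ be the largest integer with $Cr^6\ln^6r\le d$. Then $r=\Omega(d^{1/6}/\ln d)$. So $k=r^7$ is at least $c_0d^{7/6}/\ln^7d$ for a suitable $c_0>0$, and in particular $k>d$. A $(k',b)$-reconstructor with $k'\le k$ extends to a $(k,b)$-reconstructor. Now apply Proposition~\ref{reduction} to the sequence of Theorem~\ref{elusive}.
\end{proof}

\begin{corollary}\label{blackbox}
Let $d$ be sufficiently large and $b$ arbitrary. For every black-box rule there are a finite class of VC-dimension at most $d$ and a sample of it that the rule does not recover from at most $c_0d^{7/6}/\ln^7d$ examples and $b$ bits.
\end{corollary}

\begin{proof}
Take $n$ from Theorem~\ref{main}. On lists of length $n$, a black-box rule is a reconstructor on the set $\{\pm1\}^n$ of all possible columns. Let $s$ be a sample of $D_n$ with $d(s)\le d$ that this reconstructor does not recover. Restrict the $n$ coordinate functions to $\dom(s)$. The resulting list has VC-dimension $d(s)\le d$, it has $s$ as a sample, and each of its points is its own column. Hence the rule fails on $s$.
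\end{proof}

\noindent
{\bf Remark 1.} Since $b$ is arbitrary, Theorem~\ref{main} also applies when the retained examples form an ordered sequence with repetitions: this extra information fits into the message. It applies a fortiori to unlabeled, proper, and stable schemes.

\medskip\noindent
{\bf Remark 2.} Two questions remain. One is the true exponent for the empirical VC-dimension, which lies between $7/6$ and $2$. The other is whether $D_n$ can be replaced in Proposition~\ref{reduction} by a class whose VC-dimension is $d^{1+o(1)}$ on the whole ground set. By Theorem~\ref{elusive}, a positive answer would refute the sample compression conjecture itself.

\end{document}
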